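# Minimax Estimation of Stochastically Transitive Preferences in Polynomial Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** This paper studies the estimation of the winning probabilities among $n$ items from about $N=\lambda n^2$ random pairwise comparisons. Under strong stochastic transitivity, the minimax mean squared error is $n/N$ up to logarithms, while the best published polynomial-time rate is $(n/N)^{5/6}$. We propose a polynomial-time method called segmentation by ordered refinement, tests and sweeps (SORTS). When the stochastic triangle inequality also holds, SORTS attains the rate $n/N$, up to logarithms, for all $n\le N\le n^2$. This standard nonparametric preference model therefore has no polynomial gap between its statistical and computational rates. Without the triangle inequality, the same estimator is minimax up to logarithms in squared error when $N\le n^{5/3}$, and in every entrywise $\ell_q$ loss with $1\le q\le 5/3$ for all $n\le N\le n^2$. The main tool is a reweighted spectral procedure that detects rare outlying rows through their higher moments.

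## 1 Introduction

Pairwise comparisons arise in sports, search evaluation, crowdsourcing and preference learning. Their distribution is described by a matrix $M$, where $M_{ij}$ is the probability that item $i$ beats item $j$. The Bradley–Terry and Thurstone models write $M_{ij}$ as a known function of two scores. A much weaker assumption is *strong stochastic transitivity* (SST): the items have an unknown ranking, and a stronger item does at least as well as a weaker one against every opponent.

In preference learning, SST is commonly paired with the *stochastic triangle inequality* (STI), which says that the margins $|M_{ij}-1/2|$ are subadditive along the ranking (Yue et al., 2012; Falahatgar et al., 2018; Ren et al., 2020). The resulting class contains both parametric models above, the noisy sorting model, and all their mixtures with a common ranking. It is nonparametric. For example, it contains every SST matrix whose off-diagonal margins are at least $1/4$.

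Efficient estimation under SST has been studied for a decade. Following Chatterjee (2015), Shah et al. (2017) showed that SST permits the parametric rate up to logarithms, and left open whether this rate is attainable in polynomial time. With $\lambda$ comparisons per pair on average, the minimax mean squared error is $(n\lambda)^{-1}$ up to logarithms. Spectral and counting methods give $(n\lambda)^{-1/2}$, which Mao et al. (2020) improved to $(n\lambda)^{-3/4}$. Liu and Moitra (2020) obtained $n^{-5/6+o(1)}$ from $n^{o(1)}$ comparisons per pair, and Pilliat et al. (2024) obtained $(n\lambda)^{-5/6}$.

Optimal efficient procedures are known in more special situations. These include margins bounded away from zero (Shah et al., 2017), a known order of the columns (Liu and Moitra, 2020; Pilliat et al., 2023), and a bounded number of distinct entries (Graf et al., 2024). Carpentier and Verzelen (2025) survey the subject. To our knowledge, $(n\lambda)^{-5/6}$ is the best published guarantee for random comparisons even when STI is assumed.

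In this article we close the gap under SST and STI. Our method, SORTS, arranges the items into ordered segments, refines the segments until their members have nearly equal winning probabilities, and pools comparisons within them. Its mean squared error is $(n\lambda)^{-1}$ up to logarithms for every $1/n\le\lambda\le1$. Under SST alone, its mean squared error is at most
$$
(n\lambda)^{-1}+n^{-5/6}\lambda^{-1/2}
$$
up to logarithms, which is optimal for $\lambda\le n^{-1/3}$. Its $\ell_q$ risk under SST alone is optimal at all these sampling rates when $1\le q\le5/3$. We do not settle the squared-error problem over the entire SST class when $\lambda$ is much larger than $n^{-1/3}$.

Several ingredients come from earlier work. Averaging over blocks of opponents is used by Mao et al. (2020). Sorting trees driven by nonnegative, spectrally chosen weights are due to Liu and Moitra (2020) and Pilliat et al. (2023, 2024), and we use the estimator of Pilliat et al. (2023) as a subroutine. Graf et al. (2024) count errors at a fixed tolerance, as we do. Reweighted principal components and higher moments are established tools for mixture models (Brubaker and Vempala, 2008; Liu and Li, 2022). We add two ingredients. The first is a dimension reduction based on the length of a monotone curve. The second is a counting argument that converts control of block averages into control of individual entries.

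Our sampling model is that of Mao et al. (2020) and Pilliat et al. (2024). The unknown matrix $M\in[0,1]^{n\times n}$ satisfies $M_{ij}+M_{ji}=1$. Independently, each ordered pair $(i,j)$ is compared a $\mathrm{Poisson}(\lambda)$ number of times, where $1/n\le\lambda\le1$ is known. Item $i$ wins each of these comparisons independently with probability $M_{ij}$. Comparisons with $i=j$ are fair coin flips and can be simulated.

We write $M_i$ for row $i$ of $M$. The symbol $\|\cdot\|$ denotes the Euclidean norm of a vector or the operator norm of a matrix, and $\Pi_U$ denotes orthogonal projection onto $U$. The relation $a\lesssim b$ means $a\le C(\log n)^C b$ for a universal constant $C$. We assume that $n$ exceeds a universal constant. Running time counts arithmetic operations and symmetric eigendecompositions.

Section 2 describes SORTS. Section 3 states the risk bounds, and Section 4 analyzes one round of the procedure. Section 5 concludes, and Section 6 contains the proofs.

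## 2 SORTS: a data-driven segmentation procedure

Put
$$
H=\lceil\log_2(n+1)\rceil,\qquad T=2H^2+1,\qquad Q=21H^5,\qquad \nu=\lambda/Q,\qquad \zeta=c_0\log n,
$$
where $c_0$ is a sufficiently large universal constant. If $\nu<1/n$, output the constant $1/2$. All our upper bounds are then trivial, so we assume $\nu\ge1/n$ from now on.

Assign each comparison uniformly at random to one of $Q$ batches. The batches are independent samples with rate $\nu$. In a given batch, let $\nu Y_{ij}$ be the number of wins of $i$ in comparisons of the ordered pair $(i,j)$. Then
$$
\nu Y_{ij}\sim\mathrm{Poisson}(\nu M_{ij})\quad\text{independently over }(i,j). \tag{1}
$$
A batch is *fresh* for an operation if it played no part in determining the input of that operation.

### 2.1 Pooling and testing

We use the square case of the reconstruction theorem of Pilliat et al. (2023, Sections 1.2 and 4).

**Theorem 2.1** (Pilliat, Carpentier and Verzelen). *Let $1/n\le\nu<1$. Suppose that each row of $X\in[0,1]^{n\times n}$ is nondecreasing, and that an unknown permutation of the rows makes every column nondecreasing. For each entry, observe an independent $\mathrm{Poisson}(\nu)$ number of independent $\mathrm{Bernoulli}(X_{ij})$ variables. There is a polynomial-time estimator with $E\|\widehat X-X\|_F^2\lesssim n/\nu$.*

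**Pooling.** Let $J_1,\dots,J_B$ be disjoint nonempty sets of items, where every member of $J_b$ outranks every member of $J_{b+1}$. Define
$$
x_{ib}=|J_b|^{-1}\sum_{j\in J_b}M_{ij}.
$$
In a fresh batch, replace the second index $j\in J_b$ of each comparison by an independent uniform element of $J_b$. Discard the other comparisons. Arrange the columns in the order $J_1,\dots,J_B$, and append simulated columns of ones until there are $n$ columns.

Under SST, Theorem 2.1 applies to these data. Drop the appended columns from its output. Project each row onto the convex set of nondecreasing $[0,1]$-valued vectors that are constant on each $J_b$. Projection does not increase the error, so the resulting values $\widehat x_{ib}$ satisfy
$$
\mathrm{Err}:=\sum_{i=1}^n\sum_{b=1}^B|J_b|(\widehat x_{ib}-x_{ib})^2,\qquad E(\mathrm{Err})\lesssim n/\nu. \tag{2}
$$

**Testing.** Form the balanced binary search tree on the ranks $1,\dots,n$, with larger ranks denoting stronger items. Each node is an interval of ranks with a middle element $c$. Its children are the nonempty parts below and above $c$. The tree has at most $H$ levels, and all items start at the root.

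For $w\in\mathbb R^n$, define
$$
\omega(w)=\zeta\big(\|w\|/\sqrt\nu+\|w\|_\infty/\nu\big).
$$
To *test* a set $P$ of items at a node with weights $w\ge0$, use a fresh batch to compute $s_i=\langle Y_i,w\rangle$ for all $n$ items. Let $s_{(c)}$ be the $c$-th smallest score. An item $i\in P$ is rejected upward if $s_i>s_{(c)}+2\omega(w)$, and downward if $s_i<s_{(c)}-2\omega(w)$. The other items of $P$ *survive*.

### 2.2 The sweep

A sweep is a sequence of tests designed to reject unusual rows. Its inputs are a set $P$ at one node, a number $1\le m\le n$ with $|P|\le2m$, and disjoint sets $J_1,\dots,J_k$ with $\nu|J_l|\ge1$. Define vectors in $\mathbb R^k$ by
$$
\mu_i(l)=\sqrt{\frac{\nu}{|J_l|}}\sum_{j\in J_l}M_{ij},\qquad
y_i(l)=\sqrt{\frac{\nu}{|J_l|}}\sum_{j\in J_l}Y_{ij}.
$$
Testing *in direction* $w\in\mathbb R_+^k$ means testing with weight $w_l\sqrt{\nu/|J_l|}$ on $J_l$ and weight zero elsewhere.

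Start with $U=\mathbb R^k$, and let $e_1,\dots,e_k$ be the standard basis. Repeat the following stage, in which $r=\dim U$.

- **Shortening.** Test $P$ in the unit direction with coordinates $w_l=\|\Pi_Ue_l\|/\sqrt r$, and replace $P$ by its survivors. Stop if $P$ is empty or $r\le8H$.

- **Centering.** Choose any $i_0\in P$, and let $y_0$ be the value of $y_{i_0}$ in a fresh batch. Let $p$ be the smallest positive integer with $r^{p+1}\ge m^{1/3}$. Put $d=\lfloor r/(4H)\rfloor$ and $V=\{0\}$.

- **Reweighting.** Repeat the following $H$ times. Let $\Pi$ project onto $U\cap V^\perp$. From $2p$ fresh batches, form $\xi_i^{(s)}=\Pi(y_i^{(s)}-y_0)$ for $1\le s\le2p$, and put
$$
Z_i=\Big(\prod_{s=1}^{p-1}\langle\xi_i^{(2s-1)},\xi_i^{(2s)}\rangle\Big)\,\xi_i^{(2p-1)}(\xi_i^{(2p)})^{\top},
\qquad
\widehat\Gamma=\frac12\sum_{i\in P}(Z_i+Z_i^{\top}).
$$
View $\widehat\Gamma$ as an operator on $U\cap V^\perp$, and enlarge $V$ by eigenvectors of its $2d$ largest eigenvalues.

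- **Reduction.** Replace $U$ by $V$.

The new dimension is $2dH\le r/2$, so there are at most $H$ stages. Since $p\le H$, a sweep uses at most $4H^3$ batches.

### 2.3 The complete procedure

SORTS runs for $T$ rounds.

**Definition 2.1.** At the start of a round, a *segment* is a maximal set of items that occupy the same node and arrived there in the same round. A *layer* consists of all segments with the same depth, the same arrival round, and sizes in the same dyadic interval $[m,2m)$. We call $m$ the size parameter of the layer.

There are at most $TH^2$ layers. Distinct segments of a layer occupy disjoint intervals of ranks, and we list them from strongest to weakest. The *scales* are $h=2^{-1},\dots,2^{-H}$. Each round has five steps.

- **Preliminary fit.** Pool the segments of each layer $\mathcal J=(J_1,\dots,J_B)$. Denote the error in (2) by $\mathrm{Err}_{\mathcal J}$.

- **Testing.** Test each segment $I$ with weights $\mathbf 1_I$. For each layer $\mathcal J$ and each $i,i'\in I$, also test $I$ with weight $(\widehat x_{ib}-\widehat x_{i'b})_+$ on $J_b$ and zero outside the layer. Let $I'$ be the set of items that survive all these tests.

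- **Screening.** For each nonempty $I'$ and each layer $\mathcal J$, put
$$
\bar x_b^I=|I'|^{-1}\sum_{i\in I'}\widehat x_{ib},\qquad \bar x_0^I=0,\qquad \bar x_{B+1}^I=1.
$$
At scale $h$, say that $I$ *jumps at* $J_b$ if $\bar x^I_{b+1}-\bar x^I_{b-1}>h$. If $I'$ is empty, $I$ jumps nowhere. Two segments, possibly equal, are *linked* if each jumps at the other.

- **Sweeping.** Consider each segment $I$, each scale, and each layer $\mathcal J$ with size parameter at least $1/\nu$. Sweep a separate copy of $I'$ against the segments of $\mathcal J$ linked to $I$, if there are any. Use the size parameter of the layer of $I$ as $m$. Let $I^\circ$ be the members of $I'$ that survive all these sweeps. Move each item of $I\setminus I^\circ$ to the child indicated by its first rejection.

- **Refitting.** Call $I$ *steady* if $|I^\circ|\ge|I|/2$, and in that case call the members of $I^\circ$ steady too. In each layer, pool the sets $J^\circ$ of the steady segments. This gives estimates $\widehat x^\circ_{iJ}$ of $x^\circ_{iJ}=|J^\circ|^{-1}\sum_{j\in J^\circ}M_{ij}$.

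For each pair $(i,j)$, take the first round in which both items are steady, and output
$$
\widehat M_{ij}=\widehat x^\circ_{iJ},\qquad\text{where } j\in J^\circ.
$$
Proposition 4.1 shows that this round exists. If an item is ever sent to a missing child, stop and output the constant $1/2$.

Parallel operations for different segments, layers, weights or scales share their batches. A round then uses at most $7H^3$ batches, so $Q$ batches suffice. The running time is polynomial in $n$. In particular, the order $p$ affects only a scalar product of $p-1$ factors, and no tensor is stored.

## 3 Analysis of SORTS

### 3.1 Heuristics

This subsection explains the rates and is not part of the proofs. Ignore logarithms, and suppose that all segments have size $m$. To obtain total squared error $n/\nu$, we want at most $n/(\nu h^2)$ entries to differ by $h$ from their pooled values.

A monotone row has only $O(1/h)$ jumps of size $h$, so each segment has $O(1/h)$ links. The difficulty is that a few rows may differ from the rest of their segment on a few opponents. We will see that $\sqrt{m/(\nu h)}$ undetected rows per segment are affordable. Ordinary principal components need not reach this number, because small variations among the many typical rows can conceal large variations among a few.

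A sweep leaves about $\sqrt{m/h}+m^{2/3}$ exceptional rows. This is affordable when
$$
m\nu^3h^3\le1.
$$
The inequality is automatic if $\nu\le n^{-1/3}$. Under STI, items whose rows differ by $h$ have a head-to-head margin at least of order $h$. Comparisons within the segment then split it unless $m\nu h^2\le1$, which again implies the inequality.

### 3.2 Notation and regularity conditions

Write $\Delta_{ij}=|M_{ij}-1/2|$, and define the risk
$$
\mathcal R_q(\widehat M,M)=\frac1{n^2}\sum_{i,j}E|\widehat M_{ij}-M_{ij}|^q.
$$

**Condition 3.1 (SST).** The items can be relabeled so that $M_{ik}\ge M_{jk}$ for all $i\ge j$ and all $k$.

In the analysis we use this labeling, so that an item is identified with its rank. The procedure does not know it.

**Condition 3.2 (STI).** For $i>j>k$, we have $\Delta_{ik}\le\Delta_{ij}+\Delta_{jk}$.

Our proof needs only the following weaker condition.

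**Condition 3.3.** For some $L\ge0$ and all $i,j$, we have $\|M_i-M_j\|_\infty\le L\Delta_{ij}^{2/3}$.

**Proposition 3.1.** *Conditions 3.1 and 3.2 imply Condition 3.3 with $L=2$.*

Condition 3.3 also holds with $L=\gamma^{-2/3}$ if all off-diagonal margins are at least $\gamma$.

### 3.3 Main results

**Theorem 3.1.** *Under Conditions 3.1 and 3.3, for every $1/n\le\lambda\le1$, the SORTS estimator satisfies*
$$
\mathcal R_2(\widehat M,M)\lesssim\frac{1+L^{1/2}\lambda^{1/3}}{n\lambda}.
$$
*In particular, $\mathcal R_2(\widehat M,M)\lesssim(n\lambda)^{-1}$ under SST and STI.*

The procedure does not use $L$. It also has the following guarantee when no triangle inequality holds.

**Theorem 3.2.** *Under Condition 3.1 alone, for every $1/n\le\lambda\le1$ and $1\le q\le2$,*
$$
\mathcal R_q(\widehat M,M)\lesssim(n\lambda)^{-q/2}+n^{-5/6}\lambda^{-1/2}.
$$
*Consequently, $\mathcal R_q(\widehat M,M)\lesssim(n\lambda)^{-q/2}$ if either $q\le5/3$ or $\lambda\le n^{-1/3}$.*

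The matching lower bound is the usual parametric one; see Shah et al. (2017) for $q=2$. We record it for our class and losses.

**Proposition 3.2.** *There is a universal $c>0$ such that, for $1/n\le\lambda\le1$ and $1\le q\le2$, every estimator $\widetilde M$ satisfies $\mathcal R_q(\widetilde M,M)\ge c(n\lambda)^{-q/2}$ for some $M$ obeying SST and STI.*

## 4 Analysis of one round

Condition 3.1 is assumed throughout this section.

### 4.1 Tests and sweeps

Call a test *accurate* if $|s_i-\langle M_i,w\rangle|\le\omega(w)$ for all $i$.

**Proposition 4.1.**

*(a) Conditionally on its input, a test is accurate with probability at least $1-n^{-19}$. In an accurate test, items rejected upward have rank above $c$, and items rejected downward have rank below $c$. Any two survivors satisfy*
$$
|\langle M_i-M_{i'},w\rangle|\le6\omega(w). \tag{3}
$$

*(b) If all $T$ rounds are completed, any two items are steady together in some round.*

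**Theorem 4.1.** *Conditionally on the input of a sweep, with probability at least $1-n^{-8}$, every set $S$ of its survivors has the following properties.*

*(a) For all $i,i'\in S$, $\|\mu_i-\mu_{i'}\|_1\le12\zeta\sqrt k$.*

*(b) There is a core $S^*\subseteq S$ such that*
$$
|S\setminus S^*|\lesssim m^{2/3}+\sqrt{mk}+k,\qquad
\|\mu_i-\mu_{i'}\|\lesssim1\quad\text{for all }i,i'\in S^*.
$$

Let $\mathcal G$ be the event that all tests are accurate and all sweeps satisfy these conclusions. There are $\lesssim n^2$ tests and $\lesssim n$ sweeps, so $P(\mathcal G^c)\le n^{-5}$. On $\mathcal G$, every item always occupies a node containing its rank. Thus all rounds are completed, and every layer is correctly ordered.

### 4.2 Variation within steady segments

Fix a round, a scale $h$, and layers $\mathcal I,\mathcal J$ with size parameters $m,m'$. Define
$$
N(h)=\sum_{\substack{I\in\mathcal I,\ J\in\mathcal J\\ \text{both steady}}}\frac1{|J^\circ|}\,
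\#\big\{(i,j,j')\in I^\circ\times J^\circ\times J^\circ:\ |M_{ij}-M_{ij'}|>4h\big\}.
$$
Let $\chi_{\mathcal I}(h)=1$ if some steady $I\in\mathcal I$ has items $i,i'\in I^\circ$ with $\|M_i-M_{i'}\|_\infty>h$, and let it be zero otherwise.

**Theorem 4.2.** *Put $\mathcal E=n/\nu+\mathrm{Err}_{\mathcal I}+\mathrm{Err}_{\mathcal J}$. On $\mathcal G$,*
$$
N(h)\lesssim\frac{\mathcal E}{h^2}+\frac{n}{\nu^{1/2}h^{3/2}}\Big(m^{1/6}\chi_{\mathcal I}(h)+(m')^{1/6}\chi_{\mathcal J}(h)\Big).
$$

## 5 Conclusion

Under strong stochastic transitivity and the stochastic triangle inequality, the comparison matrix can be estimated in polynomial time as accurately as a Bradley–Terry matrix, up to logarithms. Under transitivity alone, the same holds for up to $n^{5/3}$ comparisons, and for up to $n^2$ comparisons in the $\ell_q$ losses with $q\le5/3$.

The remaining case is squared error for densely observed matrices that violate the triangle inequality. At $\lambda=1$, Theorem 3.2 only recovers the rate $n^{-5/6}$ of Pilliat et al. (2024). We have not optimized the logarithmic factors, which are large. The proofs also use independent Poisson batches, and do not cover a design with exactly one comparison per pair.

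## 6 Proofs

### 6.1 Proof of Proposition 3.1

Let $i>j$. If $k\le j$, then $M_{ik}-M_{jk}=\Delta_{ik}-\Delta_{jk}\le\Delta_{ij}$ by STI. If $k\ge i$, then $M_{ik}-M_{jk}=\Delta_{kj}-\Delta_{ki}\le\Delta_{ij}$, again by STI. If $j<k<i$, then $M_{ik}-M_{jk}=\Delta_{ik}+\Delta_{kj}\le2\Delta_{ij}$ by SST. All these differences are nonnegative, and $\Delta_{ij}\le\Delta_{ij}^{2/3}$. ∎

### 6.2 Proof of Theorems 3.1 and 3.2

We deduce both results from Theorem 4.2. First let $3/2\le q\le2$. All estimates lie in $[0,1]$, so $\mathcal G^c$ contributes at most $n^{-5}$ to the risk. On $\mathcal G$, in the round used for $(i,j)$,
$$
|\widehat M_{ij}-M_{ij}|^q\le2|\widehat x^\circ_{iJ}-x^\circ_{iJ}|^q+2|x^\circ_{iJ}-M_{ij}|^q. \tag{4}
$$
There are $\lesssim1$ choices of a round and two layers. It suffices to sum (4) over the steady items for one such choice.

Every pooling error satisfies
$$
E(\mathrm{Err}\cdot\mathbf 1_{\mathcal G})\lesssim n/\nu. \tag{5}
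$$
Indeed, $\mathcal G$ implies that all earlier tests were accurate. That event is determined before the pooling batch is used, and on it (2) holds conditionally.

By Hölder's inequality, the first terms in (4) sum to at most $2n^{2-q}\mathrm{Err}^{q/2}$, where $\mathrm{Err}$ is the refitting error. For the second terms, Jensen's inequality gives
$$
|x^\circ_{iJ}-M_{ij}|^q\le|J^\circ|^{-1}\sum_{j'\in J^\circ}|M_{ij}-M_{ij'}|^q.
$$
Each difference greater than $4/n$ lies in $(4h,8h]$ for some scale $h$. The second terms therefore sum to at most
$$
2n^2(4/n)^q+2\sum_h(8h)^qN(h).
$$
Now apply Theorem 4.2, the trivial bound $N(h)\le n^2$, and the inequality
$$
h^q\min\{n^2,\mathcal E/h^2\}\le n^{2-q}\mathcal E^{q/2}.
$$
Using (5), the concavity of $x\mapsto x^{q/2}$, and $\nu=\lambda/Q$, we obtain
$$
\mathcal R_q(\widehat M,M)\lesssim(n\lambda)^{-q/2}+\frac1{n\sqrt\lambda}\,
E\Big[\mathbf 1_{\mathcal G}\max h^{q-3/2}m^{1/6}\chi_{\mathcal I}(h)\Big]. \tag{6}
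$$
The maximum is over rounds, scales and layers $\mathcal I$, with $m$ the size parameter of $\mathcal I$.

Since $h\le1$ and $m\le n$, (6) proves Theorem 3.2 for $q\ge3/2$. In particular, $\mathcal R_{5/3}\lesssim(n\lambda)^{-5/6}$. For smaller $q$, use $\mathcal R_q\le\mathcal R_{5/3}^{3q/5}$. Finally, $n^{-5/6}\lambda^{-1/2}\le(n\lambda)^{-1}$ when $\lambda\le n^{-1/3}$. This completes the proof of Theorem 3.2.

For Theorem 3.1, we show that on $\mathcal G$,
$$
\chi_{\mathcal I}(h)=1\quad\Longrightarrow\quad h^3m\lesssim(1+L^3)/\nu. \tag{7}
$$
This is immediate if $\nu m<1$. Otherwise, take a steady segment $I$ that witnesses $\chi_{\mathcal I}(h)=1$. Let $i_-$ and $i_+$ be the weakest and strongest members of $I^\circ$. By SST, and by (3) for the weights $\mathbf 1_I$,
$$
\sum_{j\in I^\circ}(\Delta_{i_+j}+\Delta_{ji_-})
\le\sum_{j\in I}(M_{i_+j}-M_{i_-j})
\le12\zeta\sqrt{|I|/\nu}.
$$
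Since $|I^\circ|\ge|I|/2$, some $j\in I^\circ$ has $\Delta_{i_+j}+\Delta_{ji_-}\le24\zeta/\sqrt{\nu m}$. Applying Condition 3.3 to $(i_+,j)$ and to $(j,i_-)$ gives
$$
h<\|M_{i_+}-M_{i_-}\|_\infty\le2L(24\zeta)^{2/3}(\nu m)^{-1/3},
$$
which proves (7). For $q=2$, the second term of (6) is therefore $\lesssim(1+L^{1/2})n^{-1}\lambda^{-2/3}$. Theorem 3.1 follows. ∎

### 6.3 Proof of Proposition 3.2

Put $\delta=1/(8\sqrt{n\lambda})$ and $M_{ij}=1/2+\vartheta_i-\vartheta_j$. Choose $\vartheta_i$ independently and uniformly from $\{0,\delta\}$ for $i\le n/2$, and put $\vartheta_i=0$ otherwise. Each such matrix satisfies SST and STI, and has entries in $[3/8,5/8]$.

Changing one $\vartheta_i$ changes at most $2n$ entries. For each changed entry, the Bernoulli Kullback–Leibler divergence is at most $5\delta^2$. The two data distributions thus have divergence at most $10n\lambda\delta^2<1/2$. By Pinsker's inequality, their total variation distance is at most $1/2$.

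For $i\le n/2<j$, condition on all coordinates except $\vartheta_i$. The two-point testing bound gives $E|\widetilde M_{ij}-M_{ij}|^q\ge(\delta/2)^q/4$. Summing over these pairs proves the claim. ∎

### 6.4 Proof of Proposition 4.1

For fixed $w\in\mathbb R^n$, (1) shows that $\langle Y_i-M_i,w\rangle$ is a weighted sum of independent centered Poisson variables. Its variance is at most $\|w\|^2/\nu$, and its weights are at most $\|w\|_\infty/\nu$ in absolute value. For large $c_0$, Bernstein's inequality gives
$$
P\big(|\langle Y_i-M_i,w\rangle|>\omega(w)\big)\le n^{-20}. \tag{8}
$$
A union bound proves the probability statement.

When $w\ge0$, the means $\langle M_i,w\rangle$ are nondecreasing in $i$. An accurate test therefore has $|s_{(c)}-\langle M_c,w\rangle|\le\omega(w)$. An upward rejection implies $\langle M_i,w\rangle>\langle M_c,w\rangle$, and hence $i>c$. Downward rejections are symmetric. The scores of two survivors differ by at most $4\omega(w)$, which gives (3).

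For (b), an item visits at most $H$ nodes. At each node it is rejected in at most one round. In any other round in which it is not steady, its segment shrinks by more than half. A segment never gains members and $n<2^H$, so this happens at most $H-1$ times per node. Each item is therefore steady in all but at most $H^2$ rounds, and $T>2H^2$. ∎

### 6.5 Proof of Theorem 4.1

The vectors $\mu_i$ are coordinatewise nondecreasing in $i$. By (1), the errors $y_i-\mu_i$ are independent and centered, with covariance at most the identity.

A unit direction in $\mathbb R^k$, with any signs, corresponds to weights of Euclidean norm $\sqrt\nu$ and maximum norm at most $\nu$. Their width $\omega$ is at most $2\zeta$. Applying (8) to an orthonormal basis shows that, for any fixed projection $\Pi$ of rank at most $r$,
$$
P\big(\|\Pi(y_i-\mu_i)\|>2\zeta\sqrt r\big)\le n^{-19}. \tag{9}
$$
Each probability statement below is conditional on the preceding operations and on their success. There are $O(H^2)$ such statements, each with failure probability at most $n^{-10}$. Their union gives the probability in the theorem.

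**Step 1: the projected curve is short.** Let $i_1<\dots<i_N$ be the survivors of a shortening test with direction $w$. The increments $\mu_{i_{s+1}}-\mu_{i_s}$ are nonnegative. By the triangle inequality and (3),
$$
\sum_{s<N}\|\Pi_U(\mu_{i_{s+1}}-\mu_{i_s})\|
\le\sum_l\big(\mu_{i_N}(l)-\mu_{i_1}(l)\big)\|\Pi_Ue_l\|
=\sqrt r\,\langle\mu_{i_N}-\mu_{i_1},w\rangle
\le12\zeta\sqrt r. \tag{10}
$$
In the first stage, the second expression equals $\|\mu_{i_N}-\mu_{i_1}\|_1$. This proves (a).

Now consider a stage that continues past shortening. In a reweighting iteration, put
$$
\theta_i=\Pi(\mu_i-y_0),\qquad
\Gamma=\sum_{i\in P}\|\theta_i\|^{2p-2}\theta_i\theta_i^\top,\qquad
\Lambda=\|\Gamma\|,\qquad \eta=\|\widehat\Gamma-\Gamma\|.
$$
Independence of the batches gives $\sum_iEZ_i=\Gamma$. By (10), and by (9) applied to the centering batch with $\Pi_U$, every iteration of the stage satisfies
$$
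\|\theta_i\|^2\le\kappa:=(14\zeta)^2r\qquad\text{for all }i\in P. \tag{11}
$$

**Step 2: the sampling error.** For one copy $\xi_i$ of $\xi_i^{(s)}$, we have $E\xi_i\xi_i^\top=\theta_i\theta_i^\top+\Sigma_i$ with $0\preceq\Sigma_i\preceq\Pi$. Thus $E\|\xi_i\|^2\le2\kappa$. For two independent copies,
$$
E\langle\xi_i,\xi_i'\rangle^2=\|\theta_i\theta_i^\top+\Sigma_i\|_F^2\le(\|\theta_i\|^2+\sqrt r)^2.
$$
It follows that both $EZ_iZ_i^\top$ and $EZ_i^\top Z_i$ are bounded in the semidefinite order by
$$
2\kappa\,4^{p-1}\big(r^{p-1}+\|\theta_i\|^{4p-4}\big)(\theta_i\theta_i^\top+\Pi). \tag{12}
$$

We sum (12) using three bounds. First, $\theta_i\theta_i^\top\preceq\Pi+\|\theta_i\|^{2p-2}\theta_i\theta_i^\top$, so
$$
\Big\|\sum_i(\theta_i\theta_i^\top+\Pi)\Big\|\le4m+\Lambda.
$$
Second, (11) gives
$$
\Big\|\sum_i\|\theta_i\|^{4p-4}\theta_i\theta_i^\top\Big\|\le\kappa^{p-1}\Lambda.
$$
Third, $\sum_i\|\theta_i\|^{4p-4}$ is at most $2m$ when $p=1$, and at most $\kappa^{p-2}\operatorname{tr}\Gamma\le\kappa^{p-1}\Lambda$ when $p\ge2$. With $R=(4\kappa)^p$, the sum of (12) therefore has norm at most
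$$
\sigma^2:=3R(m+\Lambda).
$$

Let $Z_i'$ equal $Z_i$ if $\|\xi_i^{(s)}\|^2\le4\kappa$ for all $s$, and zero otherwise. Then $\|Z_i'\|\le R$. By (9) and (11), $P(Z_i'\ne Z_i)\le n^{-18}$. Also $E\|Z_i\|^2\le(2\kappa)^{2p}\le R^2$, so the Cauchy–Schwarz inequality gives $\sum_i\|EZ_i-EZ_i'\|\le R$. Neither truncation nor centering increases the second moments bounded in (12).

The matrix Bernstein inequality (Tropp, 2012, Theorem 1.6) concerns independent centered $r\times r$ matrices $S_i$. It states that if $\|S_i\|\le b$, and both $\sum_iES_iS_i^\top$ and $\sum_iES_i^\top S_i$ have norm at most $\sigma^2$, then
$$
P\Big(\Big\|\sum_iS_i\Big\|\ge x\Big)\le2r\exp\Big(-\frac{x^2/2}{\sigma^2+bx/3}\Big).
$$
Apply it to $S_i=Z_i'-EZ_i'$, viewed on $U$, with $b=2R$. With probability at least $1-n^{-10}$, we obtain $\eta\le\zeta(\sigma+R)$. Since $2\zeta\sqrt{3R\Lambda}\le\Lambda/8+24\zeta^2R$, this implies
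$$
2\eta\le\Lambda/8+26\zeta^2(\sqrt{mR}+R). \tag{13}
$$

**Step 3: one iteration contracts $\Lambda$.** Divide the polygonal curve in (10) into $d$ pieces of equal length. Choose one item from each piece that contains any, and let $W$ be the span of their vectors $\theta_i$. Then $\dim W\le d$. Since $d\ge r/(8H)$,
$$
\operatorname{dist}(\theta_i,W)\le\rho:=12\zeta\sqrt r/d\le96\zeta H/\sqrt r\qquad\text{for all }i\in P.
$$
Let $A$ be the trace of the compression of $\Gamma$ to $W^\perp$. Separating the cases $\|\theta_i\|\ge3\rho$ and $\|\theta_i\|<3\rho$ gives
$$
A=\sum_i\|\theta_i\|^{2p-2}\operatorname{dist}(\theta_i,W)^2\le\tfrac19\operatorname{tr}\Gamma+2m(3\rho)^{2p}.
$$
Also $\operatorname{tr}\Gamma\le d\Lambda+A$. Hence
$$
A/d\le\Lambda/8+3m(3\rho)^{2p}/d. \tag{14}
$$
By Cauchy interlacing, the $(2d+1)$-th largest eigenvalue of $\Gamma$ is at most the $(d+1)$-th largest eigenvalue of this compression. It is therefore at most $A/d$.

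Let $\Pi'$, $\Gamma'$ and $\Lambda'$ be the corresponding quantities after $V$ is enlarged. Since $\|\Pi'\theta_i\|\le\|\theta_i\|$, we have $\Gamma'\preceq\Pi'\Gamma\Pi'$. By Weyl's inequality, the eigenvalues of $\widehat\Gamma$ on the range of $\Pi'$ are at most $A/d+\eta$. Thus
$$
\Lambda'\le A/d+2\eta. \tag{15}
$$

Put $t=\lceil m^{2/3}+\sqrt{mk}+k\rceil$. The definition of $p$ gives
$$
m/r^{p+1}\le m^{2/3},\qquad r^p\le\max\{k,m^{1/3}\}.
$$
The second bound follows from $r\le k$ when $p=1$, and from minimality when $p\ge2$. Consequently,
$$
m(3\rho)^{2p}/d\le8H(288\zeta H)^{2p}\,t,\qquad \sqrt{mR}+R\le2(28\zeta)^{2p}\,t.
$$
Take $D=C\zeta^2H^2$ with $C$ a large universal constant. Then (13)–(15) yield
$$
\Lambda'\le\Lambda/4+D^{2p}t/2.
$$

Initially, $\Lambda\le n\kappa^p\le(14\zeta)^{2p}n^2$. Since $4^H>n^2$, after $H$ iterations we have $\Lambda\le D^{2p}t$. At the end of the stage, every unit vector $u\in U\cap V^\perp$ therefore satisfies
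$$
\sum_{i\in P}\langle\mu_i-y_0,u\rangle^{2p}\le u^\top\Gamma u\le D^{2p}t. \tag{16}
$$
In particular, among any $t$ items of $P$, at least one has $|\langle\mu_i-y_0,u\rangle|\le D$.

**Step 4: construction of the core.** Let $S$ be any set of final survivors. It is contained in $P$ at every stage. Let $S_s$ be obtained by deleting its $st$ weakest and $st$ strongest members. Put
$$
\gamma=1/(4H),\qquad s_0=\lceil\gamma^{-2}\log n\rceil,\qquad S^*=S_{s_0}.
$$
Then $|S\setminus S^*|\le2s_0t\lesssim t$. Assume that $S^*$ is nonempty, since otherwise there is nothing more to prove.

Let $\delta_s$ be the diameter of $\{\mu_i:i\in S_s\}$. We have $\delta_0^2\le\sum_l\nu|J_l|\le n$. If $\delta_{s+1}^2\le(1-\gamma^2)\delta_s^2$ for all $s<s_0$, then $\delta_{s_0}\le1$, as required. Otherwise, choose $s<s_0$ with
$$
\delta_{s+1}^2>(1-\gamma^2)\delta_s^2.
$$

Let $\mu_-,\mu_+$ be the vectors of the extreme members of $S_s$. The extreme members of $S_{s+1}$ divide $\mu_+-\mu_-$ into three nonnegative increments. These have nonnegative inner products, and the middle one has norm $\delta_{s+1}$. Each outer increment therefore has norm at most $\gamma\delta_s$. It follows that the vectors of the $t$ weakest members of $S_s$ are within $\gamma\delta_s$ of $\mu_-$. Likewise, those of the $t$ strongest are within $\gamma\delta_s$ of $\mu_+$.

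Apply the consequence of (16) to these two sets. In each completed stage, every unit $u\in U\cap V^\perp$ satisfies
$$
|\langle\mu_+-\mu_-,u\rangle|\le2\gamma\delta_s+2D.
$$
The space $\mathbb R^k$ is the orthogonal sum of at most $H$ such discarded subspaces and the last space $U$. The last space has dimension at most $8H$, and (10) applies to it. Hence
$$
\delta_s\le H(2\gamma\delta_s+2D)+12\zeta\sqrt{8H}.
$$
Since $2H\gamma=1/2$, we conclude that $\delta_{s_0}\le\delta_s\le4HD+24\zeta\sqrt{8H}\lesssim1$. This proves (b). ∎

### 6.6 Proof of Theorem 4.2

We work on $\mathcal G$, and treat unlinked and linked pairs separately.

**Step 1: the preliminary fit controls block averages.** Let $X_i$ and $\widehat X_i$ be the vectors equal to $x_{ib}$ and $\widehat x_{ib}$ on $J_b\in\mathcal J$, and zero outside the layer. Put $\varepsilon_i=\|\widehat X_i-X_i\|$, so that $\sum_i\varepsilon_i^2=\mathrm{Err}_{\mathcal J}$.

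For $i>i'$ in $I'$, put
$$
z=X_i-X_{i'}\ge0,\qquad w=(\widehat X_i-\widehat X_{i'})_+,\qquad \varepsilon=\varepsilon_i+\varepsilon_{i'}.
$$
Then $\|w-z\|\le\varepsilon$ and $\|w\|_\infty\le1$. The vector $w$ is constant on each $J_b$ and was used in a test. By (3),
$$
\|z\|^2-\varepsilon\|z\|\le\langle z,w\rangle=\langle M_i-M_{i'},w\rangle
\le6\zeta\Big(\frac{\|z\|+\varepsilon}{\sqrt\nu}+\frac1\nu\Big).
$$
Thus $\|z\|\lesssim\varepsilon+\nu^{-1/2}$. For all $i,i'\in I'$, it follows that $\|X_i-\widehat X_{i'}\|^2\lesssim\varepsilon_i^2+\varepsilon_{i'}^2+1/\nu$. Averaging over $i'\in I'$ and summing over $i$ and $I$ gives
$$
\sum_{I\in\mathcal I}\sum_{i\in I'}\sum_b|J_b|(x_{ib}-\bar x_b^I)^2\lesssim\mathcal E.
$$

Set $x_{i0}=0$ and $x_{i,B+1}=1$. For $i\in I'$ and $J=J_b$, define
$$
g_{iJ}=|x_{i,b-1}-\bar x^I_{b-1}|+|x_{i,b+1}-\bar x^I_{b+1}|.
$$
Sizes within a layer differ by a factor of at most two, so
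$$
\sum_{I\in\mathcal I}\sum_{i\in I'}\sum_{J\in\mathcal J}|J|\,g_{iJ}^2\lesssim\mathcal E. \tag{17}
$$
The same bound holds with the two layers exchanged.

**Step 2: unlinked pairs.** For $j\in J=J_b$, SST gives $x_{i,b-1}\le M_{ij}\le x_{i,b+1}$. Suppose that $I$ does not jump at $J$. Then, for $i\in I'$, the entry $M_{ij}$ is within $g_{iJ}$ of the interval $[\bar x^I_{b-1},\bar x^I_{b+1}]$. This interval has length at most $h$ and depends only on $(I,J)$. Hence, for $j,j'\in J$,
$$
|M_{ij}-M_{ij'}|\le h+2g_{iJ}.
$$
If instead $J$ does not jump at $I$, apply the same interval argument to $M_{ji}=1-M_{ij}$. For $i\in I$ and $j,j'\in J'$, it gives
$$
|M_{ij}-M_{ij'}|\le h+g_{jI}+g_{j'I}.
$$
In either case, a difference above $4h$ forces one of the displayed $g$'s to exceed $h$. An unlinked pair therefore contributes at most
$$
h^{-2}\Big(|J|\sum_{i\in I'}g_{iJ}^2+2|I|\sum_{j\in J'}g_{jI}^2\Big)
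$$
to $N(h)$. By (17), these contributions sum to $\lesssim\mathcal E/h^2$.

**Step 3: there are few links.** The sequence $\bar x_b^I$ is nondecreasing, and $\sum_b(\bar x^I_{b+1}-\bar x^I_{b-1})\le2$. Each segment is therefore linked to at most $2/h$ segments of a given layer. It follows that
$$
\sum_{I,J\text{ linked}}|I||J|\le4n\min\{m,m'\}/h.
$$
If $\min\{m,m'\}\le1/(\nu h)$, this is at most $4n/(\nu h^2)$, and the proof is complete.

Assume from now on that $m,m'>1/(\nu h)$. Then the sweeps were run in both directions. Let $k_I$ be the number of segments in $\mathcal J$ linked to $I$, so that $k_I\le2/h\le2m$. For segments with at least one link, Theorem 4.1 provides cores $I^*\subseteq I^\circ$ and $J^*\subseteq J^\circ$ with
$$
|I^\circ\setminus I^*|\lesssim m^{2/3}+\sqrt{m/h},\qquad
|J^\circ\setminus J^*|\lesssim(m')^{2/3}+\sqrt{m'/h}. \tag{18}
$$

Let $u_J(i)$ be the range of $M_{ij}$ over $j\in J^*$, and let $v_I(j)$ be its range over $i\in I^*$. The range over an empty set is zero. Define
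$$
\alpha_{IJ}=\sum_{i\in I}u_J(i),\qquad \beta_{IJ}=\sum_{j\in J}v_I(j).
$$
By SST, the ranges $v_I(j)$ are attained simultaneously by the two extreme members of $I^*$. Theorem 4.1(b) thus gives $\sum_{J\text{ linked to }I}\nu\beta_{IJ}^2/|J|\lesssim1$. The symmetric statement holds for $\alpha_{IJ}$. The layers contain at most $n/m$ and $n/m'$ segments, so
$$
\sum_{I,J\text{ linked}}\alpha_{IJ}^2\lesssim\frac{nm}{\nu m'},\qquad
\sum_{I,J\text{ linked}}\beta_{IJ}^2\lesssim\frac{nm'}{\nu m}. \tag{19}
$$

**Step 4: counting over rectangles.** Fix a linked pair of steady segments. For $i,i'\in I^\circ$ and $j,j'\in J^\circ$, write
$$
a=|M_{ij}-M_{ij'}|,\quad a'=|M_{i'j}-M_{i'j'}|,\quad
b=|M_{ij}-M_{i'j}|,\quad b'=|M_{ij'}-M_{i'j'}|.
$$
We claim that
$$
\begin{aligned}
\mathbf 1\{a>4h\}\le{}&h^{-2}u_J(i)\big[u_J(i')+v_I(j)+v_I(j')\big]\\
&+\mathbf 1\{\{i,i'\}\not\subseteq I^*\}\big(\mathbf 1\{b>h\}+\mathbf 1\{b'>h\}\big)\\
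&+\mathbf 1\{\{j,j'\}\not\subseteq J^*\}\,\mathbf 1\{a>h\}.
\end{aligned}\tag{20}
$$
Indeed, suppose that $a>4h$ and the last line vanishes. Then $j,j'\in J^*$, so $u_J(i)>h$. Since $a\le a'+b+b'$, one of $a',b,b'$ exceeds $h$. If $a'>h$, the first line is at least one. If $b>h$ or $b'>h$, the first line is at least one when $i,i'\in I^*$, and the second line is at least one otherwise.

To bound the contribution to $N(h)$, sum (20) over $i,i',j,j'$, divide by $|I^\circ||J^\circ|$, and sum over linked steady pairs. The first line contributes at most
$$
h^{-2}\sum_{I,J}\Big(\frac{|J^\circ|}{|I^\circ|}\alpha_{IJ}^2+2\alpha_{IJ}\beta_{IJ}\Big)\lesssim\frac n{\nu h^2}.
$$
Here we used $|J^\circ|/|I^\circ|\le4m'/m$, (19), and the Cauchy–Schwarz inequality.

For the second line, fix $i,i'\in I^\circ$. The differences $M_{ij}-M_{i'j}$ all have the same sign, so Theorem 4.1(a) gives
$$
\sum_{J\text{ linked to }I}\ \sum_{j\in J}|M_{ij}-M_{i'j}|\lesssim\sqrt{m'k_I/\nu}.
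$$
The number of these differences that exceed $h$ is therefore $\lesssim\chi_{\mathcal I}(h)h^{-1}\sqrt{m'k_I/\nu}$. At most $2|I^\circ||I^\circ\setminus I^*|$ ordered pairs $(i,i')$ are not contained in $I^*$.

Counting links from the side of $\mathcal J$ gives $\sum_Ik_I\le2n/(m'h)$. Hence, by the Cauchy–Schwarz inequality,
$$
\sum_I\sqrt{k_I}\le n\sqrt{\frac2{mm'h}}.
$$
By (18), the second line of (20) contributes
$$
\lesssim\chi_{\mathcal I}(h)\big(m^{2/3}+\sqrt{m/h}\big)\frac n{\sqrt{\nu m}\,h^{3/2}}
\le\frac{n\,m^{1/6}\chi_{\mathcal I}(h)}{\nu^{1/2}h^{3/2}}+\frac n{\nu h^2}.
$$

Since $a=|M_{ji}-M_{j'i}|$, the third line obeys the same bound with the layers exchanged. Adding these three contributions to that of Step 2 proves the theorem. ∎

## References

Brubaker, S. C. and Vempala, S. (2008). Isotropic PCA and affine-invariant clustering. *IEEE Symposium on Foundations of Computer Science*.

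Carpentier, A. and Verzelen, N. (2025). Statistical and computational challenges in ranking. arXiv:2512.21111.

Chatterjee, S. (2015). Matrix estimation by universal singular value thresholding. *Annals of Statistics* 43, 177–214.

Falahatgar, M., Jain, A., Orlitsky, A., Pichapati, V. and Ravindrakumar, V. (2018). The limits of maxing, ranking, and preference learning. *International Conference on Machine Learning*.

Graf, M., Carpentier, A. and Verzelen, N. (2024). Optimal level set estimation for non-parametric tournament and crowdsourcing problems. arXiv:2408.15356.

Liu, A. and Li, J. (2022). Clustering mixtures with almost optimal separation in polynomial time. *ACM Symposium on Theory of Computing*.

Liu, A. and Moitra, A. (2020). Better algorithms for estimating non-parametric models in crowd-sourcing and rank aggregation. *Conference on Learning Theory*.

Mao, C., Pananjady, A. and Wainwright, M. J. (2020). Towards optimal estimation of bivariate isotonic matrices with unknown permutations. *Annals of Statistics* 48. arXiv:1806.09544.

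Pilliat, E., Carpentier, A. and Verzelen, N. (2023). Optimal permutation estimation in crowdsourcing problems. *Annals of Statistics* 51. arXiv:2211.04092.

Pilliat, E., Carpentier, A. and Verzelen, N. (2024). Optimal rates for ranking a permuted isotonic matrix in polynomial time. *ACM–SIAM Symposium on Discrete Algorithms*. arXiv:2310.01133.

Ren, W., Liu, J. and Shroff, N. B. (2020). The sample complexity of best-$k$ items selection from pairwise comparisons. *International Conference on Machine Learning*. arXiv:2007.03133.

Shah, N. B., Balakrishnan, S., Guntuboyina, A. and Wainwright, M. J. (2017). Stochastically transitive models for pairwise comparisons: statistical and computational issues. *IEEE Transactions on Information Theory* 63, 934–959.

Tropp, J. A. (2012). User-friendly tail bounds for sums of random matrices. *Foundations of Computational Mathematics* 12, 389–434.

Yue, Y., Broder, J., Kleinberg, R. and Joachims, T. (2012). The $K$-armed dueling bandits problem. *Journal of Computer and System Sciences* 78, 1538–1556.
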